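\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{booktabs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{main*}{Main Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\pr}{pr}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\setenumerate{label=(\alph*)}

\begin{document}

\title{Hofer's energy inequality and the $C^0$ geometry of Weinstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare Hofer's metric with the topology of uniform convergence on groups of compactly supported Hamiltonian diffeomorphisms. On Euclidean space, an inequality of Hofer from 1993 bounds the energy of a diffeomorphism with given support by its $C^0$ distance to the identity. We prove that near the identity the same linear bound holds on every Weinstein manifold, and hence on all cotangent bundles of closed manifolds and all smooth affine varieties. As a consequence, Hofer's metric on these manifolds extends continuously to Hamiltonian homeomorphisms.
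\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Hofer \cite{Hof93} discovered that every compactly supported Hamiltonian diffeomorphism $\varphi$ of $\R^{2n}$ satisfies the $C^0$-energy inequality
\begin{equation}\label{equ:hofer}
\|\varphi\|\leq C\,\diam(\supp\varphi)\,\max_z|\varphi(z)-z|
\end{equation}
with a universal constant $C$. Here the Hofer norm $\|\varphi\|$ is the infimum of the time-averaged oscillations of the compactly supported Hamiltonians which generate $\varphi$. Hofer's proof uses the linear structure of $\R^{2n}$, and the inequality is false on manifolds as simple as the open ball. This leaves the problem of whether the Hofer norm is $C^0$ continuous on other manifolds of infinite volume. To our knowledge it has remained open in dimensions four and higher, even for cotangent bundles. We solve it for all Weinstein manifolds:

\begin{main*}
Let $W$ be a connected Weinstein manifold, let $d$ be a Riemannian distance on $W$, and let $K\subseteq W$ be compact. Then there are $C,\delta>0$ such that every $\varphi\in\Ham(W)$ with support in $K$ and $\max_z d(\varphi(z),z)\leq\delta$ satisfies
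\begin{equation*}
\|\varphi\|\leq C\,\max_z d(\varphi(z),z)\;.
\end{equation*}
\end{main*}

Weinstein manifolds are understood to be complete, and they may have infinite type. The hypotheses concern only the map $\varphi$: the isotopies which generate it may have large support and may pass far from the identity. The result is contained in Theorem~\ref{thm:weinstein}, which we derive from the general criterion in Theorem~\ref{thm:criterion}. We first describe its background.

\subsection{Hofer's metric and uniform convergence}

The Hofer norm defines a non-degenerate bi-invariant metric on the group of Hamiltonian diffeomorphisms \cite{Hof90,LM95}. It measures the size of a Hamiltonian, whereas the $C^0$ distance measures the effect of its flow. There is no evident reason for the second to control the first, since a large Hamiltonian supported in a small ball moves no point very far. On an exact manifold of finite volume such Hamiltonians do generate maps of large Hofer norm, as the Calabi homomorphism shows.

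For this reason Le Roux \cite{LR10}, working on surfaces, asked two weaker questions. Is the Hofer norm lower semicontinuous in the $C^0$ topology? Does the complement of a large Hofer ball have non-empty $C^0$ interior? The first question decides whether the natural extension of the norm to homeomorphisms agrees with the original norm on diffeomorphisms; see \cite[Section~5.4]{CHS24}. The second was answered for closed aspherical manifolds with unbounded spectral norm in \cite{BHS21}.

\subsection{Known continuity results}

Most positive results concern Floer-theoretic lower bounds for the Hofer norm. The spectral norm is $C^0$ continuous on $\R^{2n}$ by Viterbo \cite{Vit92}, on closed surfaces by Seyfaddini \cite{Sey13}, and on closed aspherical manifolds by Buhovsky, Humili\`ere, and Seyfaddini \cite{BHS21}. Seyfaddini also proved a Lipschitz bound for the spectral invariants of $C^0$ small isotopies which fix a ball \cite{Sey13}. On Liouville domains, Jannaud \cite{Jan21} showed that Lagrangian barcodes are locally Lipschitz for the $C^0$ distance.

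These theorems give no upper bound for the Hofer norm itself, for which one has to produce short Hamiltonian paths. Table~\ref{tab:1} compares the two kinds of results.

\begin{table}[h]
\centering
\begin{tabular}{lcc}
\toprule
 & Floer-theoretic invariants & Hofer norm \\ \midrule
closed surfaces & True (spectral norm) \cite{Sey13} & False, see \cite{Sey13} \\
interiors of Weinstein domains & True (barcodes) \cite{Jan21} & False (Calabi) \\
$\R^{2n}$ & True (spectral norm) \cite{Vit92} & True \cite{Hof93} \\
Weinstein manifolds & True (barcodes) \cite{Jan21} & \textbf{True}
\\\bottomrule
\end{tabular}
\medskip
\caption{$C^0$ continuity on Hamiltonian diffeomorphisms with support in a fixed compact set. The entry in bold is proved here.}
\label{tab:1}
\end{table}

\subsection{Relation to the displacement energy}

Commutators turn a cheap displacement of a set into short paths with prescribed end points. This principle is due to Sikorav \cite{Sik90} and to Eliashberg and Polterovich \cite{EP93}; see also \cite{BIP08}. We use it in Sikorav's form (Lemma~\ref{lem:sikorav}). We combine it with the localization of a Hamiltonian along the moving image of a hypersurface, a technique which is used for right-invariant metrics in \cite{BHP20}.

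The general plan is that of Hofer's proof of \eqref{equ:hofer}, which factors a diffeomorphism into pieces supported in thin parallel slabs; see \cite{Hof93} and \cite[Chapter~5]{HZ94}. On a Weinstein manifold this plan meets two obstacles.

First, there is no Alexander trick which joins a $C^0$ small map $\varphi$ to the identity through $C^0$ small maps. We join $\varphi$ instead to its conjugate by the time-one map of the Liouville flow. This path, which Humili\`ere used to study the Calabi invariant \cite{Hum11}, is $C^0$ small. Its end point has norm $e^{-1}\|\varphi\|$, which can be absorbed into the left-hand side of the estimate.

Second, the manifold may contain non-displaceable sets, and it has no preferred family of slabs. By Cieliebak's theorem \cite{Cie02} slabs exist in the complement of finitely many Lagrangian planes, but they degenerate along these planes. Our main construction replaces them by the level sets of a Lipschitz function which vanishes on the planes. The planes and the slabs can then be treated in a single cut. This matters because cutting off a Hamiltonian destroys the $C^0$ control which a second cut would need.

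\subsection{Application to cotangent bundles and Hamiltonian homeomorphisms}

On cotangent bundles we obtain an inequality with the same scaling as \eqref{equ:hofer}. It involves only the radius of the support in the fibers and the displacement in the base; see Theorem~\ref{thm:cotangent}. The Main Theorem also holds on the product of a Weinstein manifold with an arbitrary Liouville manifold; see Theorem~\ref{thm:weinstein}.

On all these manifolds the Hofer norm extends continuously to Hamiltonian homeomorphisms; see Corollary~\ref{cor:homeo}. In particular, Le Roux's semicontinuity question has a positive answer there for sequences with a common compact support. Moreover, every Hamiltonian homeomorphism has finite Hofer norm, which is false on the two-sphere \cite{CHS24}.

\subsection{Structure of the article}

Section~\ref{sec:general} reduces the $C^0$-energy inequality to displacement estimates. These are verified for cotangent bundles in Section~\ref{sec:cotangent} and for Weinstein manifolds in Section~\ref{sec:weinstein}. Section~\ref{sec:open} lists some remaining questions.

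\section{Hofer's metric on exact symplectic manifolds}\label{sec:general}

This section gives a sufficient condition for a $C^0$-energy inequality. The condition refers only to the displacement of sets, and not to the diffeomorphisms which are to be estimated.

\subsection{Hofer norm}\label{sec:hofer}

Let $(M,\omega)$ be a symplectic manifold without boundary and without compact components. The Hamiltonian vector field of $H$ is defined by $\iota_{X_H}\omega=-dH$, and its flow is denoted by $\varphi_H^t$. The group $\Ham(M)$ consists of the maps $\varphi^1_H$ with $H\in C^\infty_c([0,1]\times M)$. We say that $H$ is supported in $A\subseteq M$ if $\supp H_t\subseteq A$ for all $t$. With $\osc=\sup-\inf$, the Hofer norm is
\begin{equation*}
\|\varphi\|=\inf\Big\{\int_0^1\osc H_t\,dt: H\in C^\infty_c([0,1]\times M),\ \varphi_H^1=\varphi\Big\}\;.
\end{equation*}
It is symmetric, subadditive, and invariant under conjugation. Consequently,
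\begin{equation}\label{equ:commutator}
\|fgf^{-1}g^{-1}\|\leq 2\|g\|\;,\qquad\forall f,g\in\Ham(M)\;.
\end{equation}

If $\omega=d\lambda$, the Liouville field $Z$ is defined by $\iota_Z\omega=\lambda$. Its flow $Z_s$ satisfies $Z_s^*\lambda=e^s\lambda$. One calls $M$ a Liouville manifold if $Z$ is complete and $M$ is exhausted by compact domains along whose boundaries $Z$ points outward.

\subsection{Proper displacement energy}\label{sec:dis}

We use a variant of the proper displacement energy of \cite[Chapter~5]{HZ94}. For a compact set $A\subseteq M$, consider all smooth functions $G$, defined on some open neighborhood $O$ of $A$, such that $X_G$ is complete on $O$ and the sets $\varphi^j_G(A)$, $j=0,1,2,\dots$, are pairwise disjoint. Let
\begin{equation*}
E(A)=\inf_G\,\osc G\in[0,\infty]\;.
\end{equation*}
The function $E$ is monotone in $A$ and invariant under symplectomorphisms. If it is computed in an open subset of $M$ containing $A$, it can only increase.

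The first lemma is a version of Sikorav's estimate \cite{Sik90}, whose proof we include.

\begin{lemma}\label{lem:sikorav}
If $H$ is supported in the compact set $A$, then $\|\varphi_H^1\|\leq 2E(A)$.
\end{lemma}

\begin{proof}
Let $G$ be as above, bounded and normalized by $\inf G=0$, and let $T=\varphi_G^1$. All compositions below take place in $O$. Fix $m\in\mathbb N$ and set
\begin{equation*}
f_j=\varphi_H^{1-j/m}\quad(0\leq j\leq m)\;,\qquad P=\prod_{j=0}^{m-1}T^jf_jT^{-j}\;.
\end{equation*}
Maps supported in different sets $T^j(A)$ commute, and $f_m=\id$. Therefore
\begin{equation*}
PTP^{-1}T^{-1}=\varphi_H^1\prod_{j=1}^mT^j\big(f_jf_{j-1}^{-1}\big)T^{-j}\;.
\end{equation*}
Each map $f_jf_{j-1}^{-1}$ is generated by a Hamiltonian which is supported in $A$ and bounded by $\max|H|/m$. As the sets $T^j(A)$ are disjoint, the product over $j$ has norm at most $2\max|H|/m$.

Multiply $G$ by a function in $C_c^\infty(O,[0,1])$ which equals one near $\bigcup_{t\in[0,m]}\varphi_G^t(A)$. The resulting time-one map $T'\in\Ham(M)$ agrees with $T$ near $\supp P$ and satisfies $\|T'\|\leq\osc G$. Thus $T$ may be replaced by $T'$ in the commutator, and \eqref{equ:commutator} gives
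\begin{equation*}
\|\varphi_H^1\|\leq 2\osc G+\frac2m\max|H|\;.
\end{equation*}
Let $m\to\infty$ and take the infimum over $G$.
\end{proof}

All our bounds on $E$ come from the next lemma.

\begin{lemma}\label{lem:slabs}
Let $u$ be a smooth function with complete Hamiltonian flow on an open set $O\subseteq M$. Let $A\subseteq O$ be compact, and let $b>0$ be such that $\varphi_u^t(A)\cap A=\emptyset$ for all $t\geq b$. If $u(A)$ is disjoint from $c+\ell\Z$ for some $c\in\R$ and $\ell>0$, then $E(A)\leq b\ell$. In particular, if $r>0$ and $|u|\leq r$ on $A$, then $E(A)\leq 3br$.
\end{lemma}

\begin{proof}
Smoothing a sawtooth function near $c+\ell\Z$ gives an $\ell$-periodic function $h\in C^\infty(\R,[0,\ell])$ with $h'=1$ on the compact set $u(A)$. The function $G=b\,h\circ u$ has the complete flow
\begin{equation*}
\varphi_G^t(z)=\varphi_u^{tb\,h'(u(z))}(z)\;.
\end{equation*}
Hence the sets $\varphi_G^j(A)=\varphi_u^{jb}(A)$ are pairwise disjoint, and $\osc G\leq b\ell$. For the last statement take $\ell=3r$ and $c=\ell/2$.
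\end{proof}

\subsection{Relation between Hofer norm and $C^0$ distance}\label{sec:rel}

Suppose that $\omega=d\lambda$ and that $Z$ is complete. Let $K\subseteq M$ be a compact set with $Z_{-s}(K)\subseteq K$ for all $s\geq0$. Let $d$ be a continuous pseudometric on $K$ for which the maps $Z_{-s}\colon K\to K$, $s\in[0,1]$, have a common Lipschitz constant $\Lambda$. For a diffeomorphism $\varphi$ with support in $K$ and a set $D\subseteq K$ we write
\begin{equation*}
|\varphi|=\max_{z\in K}d(\varphi(z),z)\;,\qquad D(r)=\{z\in K:d(z,D)\leq r\}\;.
\end{equation*}

\begin{theorem}\label{thm:criterion}
In this setting, let $D_1,\dots,D_k\subseteq K$ be closed sets with union $D$, where $k\geq0$. Suppose that there are a function $u\colon K\to\R$ and constants $b,r_0>0$ with the following properties:
\begin{enumerate}
\item\label{item:lip} The function $u$ is $1$-Lipschitz and constant on each $D_i$.
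\item\label{item:slab} If $A\subseteq K\setminus D$ is compact and $u(A)$ is disjoint from $c+\ell\Z$ for some $c\in\R$ and $\ell>0$, then $E(A)\leq b\ell$.
\item\label{item:tube} The sets $D_i(r_0)$ are pairwise disjoint, and $E(D_i(r))\leq br$ for $0<r\leq r_0$.
\end{enumerate}
Then every $\varphi\in\Ham(M)$ with support in $K$ and $2(\Lambda+1)|\varphi|<r_0$ satisfies
\begin{equation*}
\|\varphi\|\leq 70\,(k+1)(\Lambda+1)\,b\,|\varphi|\;.
\end{equation*}
\end{theorem}

\begin{proof}
Fix $\epsilon$ with $(\Lambda+1)|\varphi|<\epsilon\leq r_0/2$.

\noindent{\bf Step 1.}
Let $\varphi_s=Z_{-s}\varphi Z_s$ and $\psi_s=\varphi_s\varphi^{-1}$ for $s\in[0,1]$. We show that $\psi_s$ is the flow of a Hamiltonian $F$ supported in $K$, and that
\begin{equation}\label{equ:absorb}
|\psi_s|\leq\epsilon\;,\qquad (1-e^{-1})\|\varphi\|\leq\|\psi_1\|\;.
\end{equation}

As $\varphi\in\Ham(M)$, Cartan's formula gives a compactly supported function $S$ with $\varphi_*\lambda-\lambda=dS$. This function is locally constant on $M\setminus K$, and $M\setminus K$ is invariant under the forward Liouville flow. Hence the relatively compact open set $\{S\neq0\}\setminus K$ is also forward invariant. Since the flow strictly expands volume, this set is empty. Thus $S$ is supported in $K$.

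The paths $\varphi_s$ and $\psi_s$ have the same velocity field $V_s=(\varphi_s)_*Z-Z$, and
\begin{equation*}
\iota_{V_s}\omega=(\varphi_s)_*\lambda-\lambda=e^{-s}d(S\circ Z_s)\;.
\end{equation*}
So $\psi_s$ is generated by $F_s=-e^{-s}S\circ Z_s$, which is supported in $Z_{-s}(K)\subseteq K$.

The map $\varphi_s$ moves only points $Z_{-s}(w)$ with $w\in K$, and it sends them to $Z_{-s}(\varphi(w))$. Therefore $|\varphi_s|\leq\Lambda|\varphi|$ and $|\psi_s|\leq|\varphi_s|+|\varphi|\leq\epsilon$. If $H$ generates $\varphi$, then $e^{-1}H\circ Z_1$ generates $\varphi_1$. Hence
\begin{equation*}
\|\varphi\|\leq\|\psi_1\|+\|\varphi_1\|\leq\|\psi_1\|+e^{-1}\|\varphi\|\;,
\end{equation*}
and \eqref{equ:absorb} follows.

\noindent{\bf Step 2.}
We factor the isotopy $\psi_s$. Let $\ell=10(k+1)\epsilon$. The set $u(D)$ has at most $k$ elements, so there is $c\in\R$ such that each of them has distance at least $5\epsilon$ from $c+\ell\Z$. By \ref{item:lip} and \ref{item:tube}, the compact sets
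\begin{equation*}
A_0=\{z\in K:\dist(u(z),c+\ell\Z)\leq2\epsilon\}\;,\qquad A_i=D_i(2\epsilon)\quad(1\leq i\leq k)
\end{equation*}
are pairwise disjoint. Let $Y=D\cup u^{-1}(c+\ell\Z)$. As $|\psi_s|\leq\epsilon$, the compact set $Y'=\bigcup_{s\in[0,1]}\psi_s(Y)$ lies in the interior of $A_0\cup\dots\cup A_k$ relative to $K$. Choose $\chi\in C^\infty(M)$ which equals one near $Y'$ and vanishes on $K\setminus(A_0\cup\dots\cup A_k)$.

Let $\alpha_s$ be the flow of $\chi F$. This Hamiltonian is a sum of $k+1$ Hamiltonians supported in the disjoint sets $A_i$. The isotopy $\beta_s=\alpha_s^{-1}\psi_s$ is generated by
\begin{equation}\label{equ:remainder}
\big((1-\chi)F_s\big)\circ\alpha_s\;.
\end{equation}
There is an open neighborhood $U$ of $Y$ in $M$ such that $\chi=1$ on $\psi_s(U)$ for all $s\in[0,1]$. Then $\alpha_s=\psi_s$ on $U$, and \eqref{equ:remainder} vanishes there. Since $\alpha_s$ preserves $K$, the Hamiltonian \eqref{equ:remainder} is supported in the compact set $B=K\setminus U$.

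\noindent{\bf Step 3.}
The sets $A_0$ and $B$ are disjoint from $D$. Moreover, $u(A_0)$ misses $c+\ell/2+\ell\Z$, and $u(B)$ misses $c+\ell\Z$. Lemma~\ref{lem:sikorav} together with \ref{item:slab} and \ref{item:tube} yields
\begin{equation*}
\|\psi_1\|\leq\|\alpha_1\|+\|\beta_1\|\leq 2\sum_{i=0}^kE(A_i)+2E(B)\leq 4kb\epsilon+4b\ell\leq44(k+1)b\epsilon\;.
\end{equation*}
Insert this into \eqref{equ:absorb}, use $44/(1-e^{-1})<70$, and let $\epsilon$ decrease to $(\Lambda+1)|\varphi|$.
\end{proof}

\section{Cotangent bundles}\label{sec:cotangent}

\subsection{Displacement in the base}\label{sec:base}

Let $N$ be a closed connected Riemannian manifold of positive dimension with distance $d_N$, and let $\pi\colon T^*N\to N$ be its cotangent bundle. The canonical Liouville flow multiplies covectors by $e^s$. We denote the disc bundle of radius $R$ by $D_R^*N$ and use the pseudometric $d(z,z')=d_N(\pi(z),\pi(z'))$. Then the requirements of Section~\ref{sec:rel} hold for $K=D_R^*N$ with $\Lambda=1$.

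If $f$ is a smooth function on an open subset of $N$, the Hamiltonian flow of $f\circ\pi$ translates the fibers by $\pm t\,df$. In particular, it is complete, and over the set $\{|df|\geq\kappa\}$ it displaces $D_R^*N$ at all times $t>2R/\kappa$. Displacement by such flows was studied for open base manifolds by Irie \cite{Iri14}.

\subsection{Lipschitz functions with gradient bounded below}

To obtain a linear estimate we need a function whose gradient does not become small near its singular points.

\begin{lemma}\label{lem:conical}
There are a finite set $P\subseteq N$, a constant $\kappa\in(0,1]$, and a $1$-Lipschitz function $f\colon N\to\R$ which is smooth on $N\setminus P$ and satisfies $|df|\geq\kappa$ there.
\end{lemma}

\begin{proof}
Start from a Morse function with critical set $P$. In disjoint charts $\{|q|<\rho\}$ around the critical points it equals a constant plus $Q(q)=\sum_j\pm q_j^2$. Let $\mu\colon[0,\infty)\to[0,1]$ be smooth and concave, linear near zero with $\mu(0)=0$, and equal to one on $[\rho/2,\infty)$. Then $0\leq r\mu'(r)\leq\mu(r)$.

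Replace $Q(q)$ by $Q(q)/\mu(r)$, where $r=|q|$. This multiplies the spherical part of the Euclidean gradient by $1/\mu$ and its radial part by $(1-r\mu'/(2\mu))/\mu$. As $|\nabla Q|=2r$, the length of the new gradient lies between $r/\mu(r)$ and $2r/\mu(r)$. These quantities are bounded above and below by positive constants on $(0,\rho)$. A small multiple of the modified function has the required properties.
\end{proof}

\subsection{The energy inequality on cotangent bundles}

\begin{theorem}\label{thm:cotangent}
For $N$ as in Section~\ref{sec:base} there are $C,\delta>0$ with the following property. If $R>0$, and if $\varphi\in\Ham(T^*N)$ has support in $D_R^*N$ and moves base points by at most $\delta$, then
\begin{equation*}
\|\varphi\|\leq C\,R\,\max_z d_N\big(\pi(\varphi(z)),\pi(z)\big)\;.
\end{equation*}
\end{theorem}

\begin{proof}
Take $f$, $\kappa$, and $P=\{q_1,\dots,q_k\}$ from Lemma~\ref{lem:conical}. We apply Theorem~\ref{thm:criterion} with $K=D_R^*N$, $u=f\circ\pi$, $D_i=K\cap\pi^{-1}(q_i)$, and $b=15R/\kappa$. Condition~\ref{item:lip} is clear, and \ref{item:slab} follows from Lemma~\ref{lem:slabs} with $O=T^*(N\setminus P)$.

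Choose $r_0>0$ so small that the balls of radius $2r_0$ around the points $q_i$ are disjoint and carry smooth functions $w_i$ with $w_i(q_i)=0$ and $\frac12\leq|dw_i|\leq1$. For $r\leq r_0$ one has $|w_i\circ\pi|\leq r$ on $D_i(r)$, and the flow of $w_i\circ\pi$ displaces this set at all times $t\geq5R$. Lemma~\ref{lem:slabs} gives $E(D_i(r))\leq15Rr$, which is \ref{item:tube}. The theorem follows because $k$, $\kappa$, and $r_0$ do not depend on $R$.
\end{proof}

\section{Weinstein manifolds and Hamiltonian homeomorphisms}\label{sec:weinstein}

A general Weinstein manifold has no projection along which a function could be pulled back. We construct the function $u$ directly, with the cocores of the critical handles in the role of the cotangent fibers over $P$.

\subsection{Weinstein manifolds and their cocores}\label{sec:cocores}

A Weinstein manifold is a Liouville manifold $W$ of dimension $2n\geq2$ whose Liouville field is gradient-like for some exhausting Morse function $\Phi$. It has finite type if $\Phi$ has finitely many critical points. Cotangent bundles of closed manifolds and closed complex submanifolds of $\mathbb C^m$, with their standard symplectic forms, admit such structures. If $K$ is a regular sublevel set of $\Phi$, then the open set $\bigcup_{s}Z_s(K)$ is the completion of $K$ and is a Weinstein manifold of finite type.

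We need the following known facts.
\begin{enumerate}[label=(W\arabic*)]
\item\label{w1} All critical points have index at most $n$. The unstable manifold of a critical point of index $n$ is Lagrangian and diffeomorphic to $\R^n$ \cite[Chapter~11]{CE12}.
\item\label{w2} On a Weinstein manifold of finite type the handles can be reordered by a Weinstein homotopy so that the critical points of index $n$ lie on one level, above all other critical points. A Weinstein homotopy does not change the symplectomorphism type \cite[Chapters~11 and~12]{CE12}.
\item\label{w3} A Weinstein manifold without critical points of index $n$ is symplectomorphic to a product $\Sigma\times\R^2$, where $\Sigma$ is a symplectic manifold of dimension $2n-2$; see \cite{Cie02} and \cite[Chapter~14]{CE12}. For $n=1$ this is a disjoint union of planes.
\end{enumerate}

\begin{lemma}\label{lem:cocores}
A Weinstein manifold of finite type contains disjoint, properly embedded Lagrangian submanifolds $L_1,\dots,L_k\cong\R^n$, $k\geq0$, whose complement is symplectomorphic to a product $\Sigma\times\R^2$.
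\end{lemma}

\begin{proof}
Arrange the critical points as in \ref{w2}, and let $L_i$ be the unstable manifolds of those of index $n$. They are Lagrangian by \ref{w1}. They are properly embedded because there are no critical points on higher levels. Let $c$ be a regular value which lies above all critical points of index less than $n$ and below those of index $n$. A point lies outside of $\bigcup_iL_i$ exactly if its backward Liouville trajectory enters $\{\Phi\leq c\}$. So the complement of $\bigcup_iL_i$ is the completion of this sublevel set, and \ref{w3} applies.
\end{proof}

\subsection{Slab functions with prescribed zeros}

Let $X=\Sigma\times\R^2$ have dimension $2n$ and symplectic form $\omega_\Sigma+dx\wedge dy$. The Hamiltonian flow of $x$ translates $y$. The next lemma produces functions with the same behavior which vanish on a given germ of an $n$-dimensional submanifold.

\begin{lemma}\label{lem:graph}
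Let $\Gamma\subseteq X$ be a submanifold of dimension $n$, and let $\Gamma_0\subseteq\Gamma$ be a compact submanifold of dimension at most $n-1$. Then there are $\hat u,\hat v\in C^\infty(X)$ such that
\begin{enumerate}
\item the flow of $\hat u$ is complete and satisfies $\hat v\circ\varphi_{\hat u}^t=\hat v+t$ for all $t\in\R$, and
\item $\hat u$ vanishes on a neighborhood of $\Gamma_0$ in $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pr\colon X\to\Sigma\times\R$ be the projection which forgets $x$. We first find $h\in\Ham(X)$ such that $\pr\circ h$ embeds a neighborhood of $\Gamma_0$ in $\Gamma$.

Let $\mathcal Y$ be either the manifold of non-zero tangent vectors of $X$ or the manifold of pairs of distinct points of $X$. Let $\mathcal B\subseteq\mathcal Y$ consist of the vectors in the kernel of $d\pr$ in the first case, and of the pairs with equal projections in the second. In both cases $\mathcal B$ is a submanifold of codimension $2n-1$. The vector fields induced on $\mathcal Y$ by compactly supported Hamiltonians span every tangent space of $\mathcal Y$. This is clear for pairs. For tangent vectors it holds because the $2$-jet of a Hamiltonian at a point is arbitrary and the linear symplectic group is transitive on non-zero vectors.

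Now let $\mathcal A$ be a compact subset of a submanifold of $\mathcal Y$ of dimension at most $2n-2$. Choose Hamiltonians $H_1,\dots,H_m$ whose induced fields span $T\mathcal Y$ along $\mathcal A$, and set $h_\tau=\varphi_{H_1}^{\tau_1}\cdots\varphi_{H_m}^{\tau_m}$. The map $\tau\mapsto h_\tau(\xi)$ is a submersion for $\tau$ near zero and $\xi$ near $\mathcal A$. Parametric transversality shows that $h_\tau(\mathcal A)\cap\mathcal B=\emptyset$ for almost all small $\tau$.

Apply this first to the unit vectors in $T\Gamma|_{\Gamma_0}$. We obtain $h_1\in\Ham(X)$ such that $\pr\circ h_1|_\Gamma$ is an immersion along $\Gamma_0$. By compactness there is $\eta>0$ such that, for all $h$ sufficiently $C^1$ close to $h_1$, the map $\pr\circ h|_\Gamma$ is an immersion along $\Gamma_0$ and separates distinct points of $\Gamma_0$ at distance less than $\eta$. Apply the argument a second time, to the image under $h_1$ of the set of pairs in $\Gamma_0$ at distance at least $\eta$. This gives $h\in\Ham(X)$ such that $\pr\circ h|_\Gamma$ is an immersion along $\Gamma_0$ and injective on $\Gamma_0$. Such a map embeds a neighborhood $\Gamma'$ of $\Gamma_0$.

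After shrinking $\Gamma'$ there is $g\in C_c^\infty(\Sigma\times\R)$ with $x=g\circ\pr$ on $h(\Gamma')$. The Hamiltonian vector field of $x-g\circ\pr$ is $\partial_y-X_{g\circ\pr}$. The second term has no $y$-component, does not depend on $x$, and vanishes outside of $\pr^{-1}(\supp g)$. So the flow is complete and increases $y$ at unit speed. The functions $\hat u=(x-g\circ\pr)\circ h$ and $\hat v=y\circ h$ have the required properties.
\end{proof}

\subsection{The energy inequality on Weinstein manifolds}

The Main Theorem is the special case of the following result in which $V$ is a point.

\begin{theorem}\label{thm:weinstein}
Let $M=W\times V$, where $W$ is a connected Weinstein manifold and $V$ is a connected Liouville manifold or a point. Let $d$ be a Riemannian distance on $M$, and let $K\subseteq M$ be compact. Then there are $C,\delta>0$ such that $\|\varphi\|\leq C|\varphi|$ for all $\varphi\in\Ham(M)$ with support in $K$ and $|\varphi|\leq\delta$.
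\end{theorem}

\begin{proof}
In Steps 1--4 we verify the hypotheses of Theorem~\ref{thm:criterion} for $M=W$. The factor $V$ is added in Step~5.

\noindent{\bf Step 1.}
We choose coordinates near the cocores. Enlarge $K$ to a regular sublevel set of $\Phi$. Then the requirements of Section~\ref{sec:rel} hold. Apply Lemma~\ref{lem:cocores} to the completion $W'\subseteq W$ of $K$, and set
\begin{equation*}
X=W'\setminus\bigcup_iL_i\cong\Sigma\times\R^2\;,\qquad D_i=K\cap L_i\;,\qquad D=\bigcup_iD_i\;.
\end{equation*}
Upper bounds for $E$ in $X$ or in $W'$ are also upper bounds in $W$.

Let $p$ be a global coordinate on $L_i\cong\R^n$, and choose $R$ such that $D_i\subseteq\{|p|<R\}$ for all $i$. The Lagrangian neighborhood theorem, applied around the compact discs $\{|p|\leq3R\}$, gives $\rho>0$ and disjoint Darboux charts
\begin{equation*}
U_i=\{(q,p)\in\R^n\times\R^n:|q|<\rho,\ |p|<3R\}\subseteq W'
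\end{equation*}
with $U_i\setminus X=U_i\cap L_i=\{q=0\}$. Since $K$ is compact and misses $\{q=0,\ R\leq|p|\leq3R\}$, we may decrease $\rho$ to achieve
\begin{equation}\label{equ:margin}
K\cap U_i\subseteq\{|p|<R\}\;.
\end{equation}

Set $a=\rho/8$. Let $\Gamma\subseteq X$ be the union, over all the charts, of the cylinders
\begin{equation*}
\{(a\theta,s\theta):\theta\in S^{n-1},\ |s|<R\}\;,
\end{equation*}
and let $\Gamma_0\subseteq\Gamma$ be the union of the spheres $\{s=0\}$. Take $\hat u,\hat v$ from Lemma~\ref{lem:graph}. There is $\sigma\in(0,1)$ such that in each chart
\begin{equation}\label{equ:zeros}
\hat u(a\theta,s\theta)=0\;,\qquad\forall\theta\in S^{n-1},\ |s|\leq\sigma R\;.
\end{equation}

\noindent{\bf Step 2.}
We push $K\setminus D$ into a compact subset of $X$. Choose a smooth function $\gamma$ on $[0,\rho)$ with
\begin{equation*}
\gamma(0)=a\;,\qquad\gamma'(0)=1/\sigma\;,\qquad\gamma'\geq\tfrac12\;,\qquad\gamma(r)\geq r\;,\qquad\gamma(r)=r\ \text{ for }r\geq\rho/2\;.
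\end{equation*}
This is possible because $a<\rho/4$: after an arbitrarily short initial rise, $\gamma(r)-r$ can descend to zero before $r=\rho/2$ with slope at least $-\frac12$. Let $\gamma_t(r)=(1-t)r+t\gamma(r)$ for $t\in[0,1]$. The cotangent lifts of the embeddings $r\theta\mapsto\gamma_t(r)\theta$ of the punctured ball are
\begin{equation}\label{equ:lift}
J_t(r\theta,p)=\Big(\gamma_t(r)\theta,\ \frac{\langle p,\theta\rangle}{\gamma_t'(r)}\,\theta+\frac{r}{\gamma_t(r)}\big(p-\langle p,\theta\rangle\theta\big)\Big)\;.
\end{equation}
They enlarge $|p|$ by a factor of at most two. Thus they are symplectic embeddings of $\{0<|q|<\rho,\ |p|<R\}$ into $U_i\cap X$, and they equal the identity where $|q|\geq\rho/2$. By \eqref{equ:margin} we can define $J\colon K\setminus D\to X$ to be $J_1$ in the charts and the identity elsewhere. Its image lies in the compact subset
\begin{equation*}
K^*=\Big(K\setminus\bigcup_i\{z\in U_i:|q|<\rho/2\}\Big)\cup\bigcup_i\{z\in U_i:a\leq|q|\leq\rho/2,\ |p|\leq2R\}
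\end{equation*}
of $X$.

On every compact set $A\subseteq K\setminus D$ the map $J$ agrees with an element of $\Ham(X)$. Indeed, the set $A_i=A\cap\{z\in U_i:|q|\leq\rho/2\}$ is compact by \eqref{equ:margin}. Up to sign, the isotopy $J_t$ is generated by the pairing of $p$ with the velocity field of the radial isotopy. This Hamiltonian is smooth on the relatively open subset $\{|q|>ta\}$ of $[0,1]\times U_i$ and vanishes for $|q|\geq\rho/2$. Multiply it by a function with compact support in this subset which equals one near $\{(t,J_t(z)):t\in[0,1],\ z\in A_i\}$. The resulting flow agrees with $J_t$ on $A_i$ and fixes the other points of $A$. The product of these time-one maps over $i$ is the required extension.

Let $b_0>\osc(\hat v|_{K^*})$. The flow of $\hat u$ displaces $K^*$ at all times $t\geq b_0$. By Lemma~\ref{lem:slabs} and the invariance of $E$, every compact $A\subseteq K\setminus D$ therefore satisfies
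\begin{equation}\label{equ:slabbound}
\hat u(J(A))\cap(c+\ell\Z)=\emptyset\quad\Longrightarrow\quad E(A)\leq b_0\ell\;.
\end{equation}
The constant $b_0$ does not depend on the distance between $A$ and $D$.

\noindent{\bf Step 3.}
Define $u_0=\hat u\circ J$ on $K\setminus D$ and $u_0=0$ on $D$. We show that $u_0$ is Lipschitz. As $K$ is compact, it suffices to do this locally. Near a point of $K\setminus D$ the function $u_0$ is the restriction of a smooth function.

Near $D$ we use polar coordinates $q=r\theta$. For $t=1$ the right-hand side of \eqref{equ:lift} is a smooth map from $[0,\rho)\times S^{n-1}\times\{|p|<R\}$ to $X$, including at $r=0$. There it takes the value $(a\theta,\sigma\langle p,\theta\rangle\theta)$, at which $\hat u$ vanishes by \eqref{equ:zeros}. Hence
\begin{equation*}
\hat u(J_1(r\theta,p))=r\,w(r,\theta,p)
\end{equation*}
for a function $w$ which is smooth up to $r=0$. In the coordinates $(q,p)$ this function extends continuously by zero to $\{q=0\}$. Elsewhere its gradient has the radial, spherical, and $p$-components
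\begin{equation*}
w+r\,\partial_rw\;,\qquad\nabla_\theta w\;,\qquad r\,\nabla_pw\;,
\end{equation*}
which are bounded near each point of $\{q=0,\ |p|<R\}$. A line segment either lies in $\{q=0\}$ or meets this set at most once. Integration along segments now gives the local Lipschitz bound.

Let $L\geq1$ be a Lipschitz constant of $u_0$. Then $u=u_0/L$ satisfies \ref{item:lip} of Theorem~\ref{thm:criterion}. By \eqref{equ:slabbound} it satisfies \ref{item:slab} for every $b\geq Lb_0$.

\noindent{\bf Step 4.}
We verify \ref{item:tube}. Fix $i$ and a point $q_0\in\R^n$ with $|q_0|=a$. Apply Lemma~\ref{lem:graph} to the disc $\{q=q_0,\ |p|<R\}\subseteq U_i\cap X$ and its center, and denote the resulting functions by $\hat u_i,\hat v_i$. For $\tau>0$ consider the affine symplectic isotopy
\begin{equation*}
(q,p)\mapsto(tq_0+e^{\tau t}q,\ e^{-\tau t}p)\;,\qquad t\in[0,1]\;.
\end{equation*}
It moves $D_i$ within a compact subset of $U_i$. If $\tau$ is large, the final image of $D_i$ lies in the zero set of $\hat u_i$. Cutting off the generating Hamiltonian gives $h_i\in\Ham(W')$ with $h_i(D_i)\subseteq X$ and $\hat u_i\circ h_i=0$ on $D_i$.

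Choose $r_0$ so small that the sets $D_i(r_0)$ are disjoint and $h_i(D_i(r_0))\subseteq X$ for all $i$. There is a constant $C_i$ such that $|\hat u_i|\leq C_ir$ on $h_i(D_i(r))$ for $r\leq r_0$. Let $b_i$ exceed the oscillation of $\hat v_i$ on the compact set $h_i(D_i(r_0))$. Lemma~\ref{lem:slabs} gives
\begin{equation*}
E(D_i(r))\leq3b_iC_i\,r\;,\qquad0<r\leq r_0\;.
\end{equation*}
So \ref{item:tube} holds for large $b$, and Theorem~\ref{thm:criterion} proves the statement for $M=W$.

\noindent{\bf Step 5.}
For $M=W\times V$, enlarge $K$ to $K_W\times K_V$. Here $K_W$ is a regular sublevel set in $W$, and $K_V$ is a compact domain which is invariant under the backward Liouville flow of $V$. Pull back the distance, the function $u$, and the sets $D_i$ from $K_W$ by the projection $\pi_W$. Pulling back the functions $G$ in the definition of $E$ shows that $E(A)\leq E(\pi_W(A))$ for compact $A\subseteq M$. Thus the hypotheses of Theorem~\ref{thm:criterion} hold for the product Liouville form and the pulled-back pseudometric. On $K$ this pseudometric is bounded by a multiple of $d$, which completes the proof.
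\end{proof}

\begin{remark}
The Main Theorem cannot be improved in any of the following respects.
\begin{enumerate}
\item The linear rate is optimal. If $H$ equals a Darboux coordinate on a small cube, then for small $t>0$ the map $\varphi_H^t$ displaces a symplectic ball of capacity comparable to $t$. By the energy-capacity inequality \cite{LM95,FS07}, both $\|\varphi_H^t\|$ and $|\varphi_H^t|$ are comparable to $t$.
\item The threshold $\delta$ is needed. If $H\in C_c^\infty(T^*N)$ equals one on the zero section, Lagrangian spectral invariants give $\|\varphi_H^t\|\geq t$ \cite{MVZ12}, while $|\varphi_H^t|$ remains bounded.
\item The Hamiltonians in the definition of the norm must be allowed to leave any given compact set. On the interior of a Weinstein domain the Calabi homomorphism is bounded by the volume times the Hofer norm. Hamiltonians of integral one supported in shrinking balls then show that this norm is not $C^0$ continuous.
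\end{enumerate}
\end{remark}

\subsection{Hofer's metric on Hamiltonian homeomorphisms}

Let $\overline{\Ham}(M)$ be the set of homeomorphisms of $M$ which are uniform limits of sequences in $\Ham(M)$ with supports in a common compact set. We call such a sequence an approximating sequence. Products and inverses of approximating sequences approximate the products and inverses of their limits, so $\overline{\Ham}(M)$ is a group.

\begin{corollary}\label{cor:homeo}
Let $M$ be as in Theorem~\ref{thm:weinstein}, and let $\varphi\in\overline{\Ham}(M)$. Then every approximating sequence $(\varphi_j)$ of $\varphi$ is a Cauchy sequence for Hofer's metric, and
\begin{equation*}
\|\varphi\|:=\lim_{j\to\infty}\|\varphi_j\|
\end{equation*}
is finite and independent of the sequence. This defines a non-degenerate, conjugation invariant norm on $\overline{\Ham}(M)$ which agrees with the Hofer norm on $\Ham(M)$.
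\end{corollary}

\begin{proof}
One has $|\varphi_j\varphi_l^{-1}|=\max_zd(\varphi_j(z),\varphi_l(z))$, so $\|\varphi_j\varphi_l^{-1}\|\to0$ as $j,l\to\infty$ by Theorem~\ref{thm:weinstein}. Interlacing two approximating sequences shows that the limit of the norms depends only on $\varphi$. For $\varphi\in\Ham(M)$ one may use the constant sequence. Symmetry, subadditivity, and conjugation invariance pass to the limit.

If $\varphi\neq\id$, then $\varphi$ displaces a closed symplectic ball, and so does $\varphi_j$ for large $j$. The energy-capacity inequality \cite{LM95,FS07} then bounds $\|\varphi_j\|$ away from zero.
\end{proof}

\section{Open problems and conjectures}\label{sec:open}

\subsection{General Liouville manifolds}

Theorem~\ref{thm:criterion} applies to every Liouville manifold, and the Weinstein condition entered only through Lemma~\ref{lem:cocores}. It is not necessary for the inequality: if $V$ has homology above its middle dimension, then $\R^2\times V$ is covered by Theorem~\ref{thm:weinstein} for every such $V$, and so is $T^*S^1\times V$, which has homology above its own middle dimension and is therefore not Weinstein. This suggests the following.

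\begin{conjecture}
The Main Theorem holds on every connected Liouville manifold.
\end{conjecture}

By Step~1 in the proof of Theorem~\ref{thm:criterion} it would be enough to treat $C^0$ small isotopies. Without a splitting as in Lemma~\ref{lem:cocores} one is led to cut such an isotopy several times, and we do not know how to retain control between the cuts.

\subsection{Dependence on the support}

In \eqref{equ:hofer} and in Theorem~\ref{thm:cotangent} the constant grows linearly with the size of the support. The constant in Theorem~\ref{thm:weinstein} comes from a general position argument and is not explicit. On a Weinstein manifold of finite type, equipped with a Riemannian metric which is conical at infinity, it would be interesting to know whether it can be chosen proportional to the diameter of $K$.

\end{document}
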